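\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\Di}{Div}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\BD}{\mathbb D}
\newcommand{\BI}{\mathbb I}
\newcommand{\BT}{\mathbb T}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CV}{\mathcal V}
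\newcommand{\CX}{\mathcal X}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}

\begin{document}

\title[Singularities in the viscous Rayleigh--Taylor problem]{Splash singularities from arbitrarily small smooth perturbations in the viscous Rayleigh--Taylor problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35Q30; Secondary: 35R35, 76E17.}
\keywords{Free boundary problem, Navier--Stokes equations, Rayleigh--Taylor instability, splash singularity, ancient solution}

\begin{abstract}
A layer of viscous incompressible liquid hanging from a flat ceiling, without surface tension, is Rayleigh--Taylor unstable. We prove that this instability can end in a singularity, however small and smooth the perturbation is. More precisely, if the Galileo number is below an absolute constant, then the free surface Navier--Stokes equations have a smooth solution which converges to the flat layer in $C^\infty$ as $t\to-\infty$ and whose surface touches itself at a finite time. The solution is first built for the Stokes equations, where finitely many nested notches amplify a weak compression of the surface. Inertia is then restored uniformly on the infinite time interval.
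\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Description of the problem}
We study the free boundary problem
\begin{equation}\label{eq:RT}\tag{$RT$}
\left\{\begin{aligned}
\rho(\pa_t v+v\cdot\nabla v)-\Di\BT(v,p)=\rho\mathsf g\,e_N,\quad \di v=0&\quad\mbox{in}\quad\Om_t,\\
\BT(v,p)n_t=0,\quad V_t=v\cdot n_t&\quad\mbox{on}\quad\Ga_t,\\
v=0&\quad\mbox{on}\quad\{x_N=-b_0\},
\end{aligned}\right.
\end{equation}
in $(\R/L\mathbb Z)^{N-1}\times\R$, $N\ge2$. The liquid fills the region $\Om_t$ between the wall $\{x_N=-b_0\}$ and the free surface $\Ga_t$, which has outer unit normal $n_t$ and normal velocity $V_t$. The stress tensor is
\[
\BT(v,p):=\mu\BD(v)-p\BI,\qquad \BD(v):=\nabla v+(\nabla v)^\top,
\]
and the density $\rho$, the viscosity $\mu$ and the gravity $\mathsf g$ are positive constants. The $x_N$-axis points downwards. Thus the wall is a ceiling, and the equilibrium
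\begin{equation}\label{eq:equil}
\Om_t=\{-b_0<x_N<0\},\qquad v=0,\qquad p=\rho\mathsf gx_N
\end{equation}
is a hanging layer. The importance of inertia is measured by the Galileo number
\[
\mathrm{Ga}:=\rho^2\mathsf gb_0^3/\mu^2 ,
\]
which is small for thin or very viscous layers. Small perturbations of \eqref{eq:equil} grow. The question addressed here is whether they at least stay regular for all time.
\medskip

We first recall what is known. Local solvability of problems of this type goes back to V.A.~Solonnikov \cite{Sol}, who introduced the Lagrangian approach that we follow, and to J.T.~Beale \cite{Bea}. When gravity points towards the wall, small smooth periodic perturbations are global and decay, see Y.~Hataya \cite{Hat} and Y.~Guo and I.~Tice \cite{GT}.
\smallbreak

For the opposite sign of gravity, the linear instability is classical \cite{Ray,Tay,Cha}, and hanging viscous films were investigated asymptotically and numerically in \cite{YH}. Nonlinear instability for two viscous fluids was proved by J.~Pr\"uss and G.~Simonett \cite{PS} with surface tension, and by Y.~Wang and I.~Tice \cite{WT} with or without it. These theorems follow the solution until it leaves a small neighbourhood of the equilibrium. The later evolution has been studied for two Stokes fluids of equal viscosity. In that case F.~Gancedo, R.~Granero-Belinch\'on and E.~Salguero \cite{GGS1} showed that the interface is globally regular even in the unstable regime. Together with Z.~Hu and Y.~Yao \cite{GGHSY}, they recently proved that its length or its curvature grows without bound in infinite time, under symmetry assumptions.
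\smallbreak

On the other hand, a free surface may touch itself while staying smooth. Such \emph{splash singularities} were found by A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo and J.~G\'omez-Serrano for water waves \cite{CCFGG1} and for the Navier--Stokes equations \cite{CCFGG2}, and by D.~Coutand and S.~Shkoller \cite{CS} for viscous flows in two and three dimensions. These constructions are local in time, and they start from a surface which almost touches itself. To our knowledge, it has remained open whether a singularity can develop from a small smooth perturbation of \eqref{eq:equil}.

\subsection{Main results}
Let $\Om_*$ be the layer in \eqref{eq:equil} and let $\Ga_*$ be its free surface.

\begin{defi}\label{def:splash}
A solution of \eqref{eq:RT} is \emph{regular} on a time interval if there is a $C^\infty$ family of embeddings $X(\cdot,t)$ of $\ov{\Om_*}$ onto $\ov{\Om_t}$ such that $\pa_tX=v\circ X$ and $p\circ X$ is $C^\infty$. It \emph{ends in a splash} at time $T$ if the following holds.
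\begin{itemize}
\item $X$ and $p\circ X$ extend smoothly up to $t=T$, and $\nabla X(\cdot,T)$ is invertible everywhere.
\item $X(\cdot,T)$ is not injective, and any two distinct points with the same image lie on $\Ga_*$.
\end{itemize}
\end{defi}

\begin{theo}\label{thm:main}
There is an absolute constant $G_0>0$ with the following property. Let $N\ge2$, $L\ge b_0$ and $\mathrm{Ga}\le G_0$. Then \eqref{eq:RT} has a regular solution on $]-\infty,0[$ which ends in a splash at $t=0$ and satisfies
\[
\lim_{t\to-\infty}\Big(\|X(\cdot,t)-\id\|_{C^k(\ov{\Om_*})}+\|v(\cdot,t)\|_{C^k(\ov{\Om_t})}\Big)=0\qquad\mbox{for every }k\in\mathbb N.
\]
In particular, every $C^\infty$ neighbourhood of the equilibrium \eqref{eq:equil} contains initial data whose solution becomes singular in finite time.
\end{theo}

Most of the work concerns the problem without inertia.

\begin{theo}\label{thm:stokes}
Let $N\ge2$ and $L\ge b_0$, and delete the term $\rho(\pa_tv+v\cdot\nabla v)$ from \eqref{eq:RT}. Then the conclusion of Theorem \ref{thm:main} holds for all $\rho,\mu,\mathsf g>0$.
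\end{theo}

A planar solution gives a solution in every dimension, so we take $N=2$ from now on. Choose an integer $m$ with $b_0\le L/m\le2b_0$, and look for solutions of period $L/m$. Take $L_0:=L/(2\pi m)$ and $\mu/(\rho\mathsf gL_0)$ as units of length and time. Then only two parameters remain, namely
\begin{equation}\label{eq:param}
b:=b_0/L_0\in[\pi,2\pi]\qquad\mbox{and}\qquad\ep:=\rho^2\mathsf gL_0^3/\mu^2\le\mathrm{Ga}.
\end{equation}
Set $\Om:=(\R/2\pi\mathbb Z)\times]-b,0[$, $\Ga:=\{\xi_2=0\}$ and $\Ga_-:=\{\xi_2=-b\}$. For a map $X$ on $\Om$ with Jacobian matrix $\nabla X$, we write
\[
J:=\det\nabla X,\qquad\CA:=J(\nabla X)^{-\top},\qquad
\BD_X(u):=\nabla u(\nabla X)^{-1}+\big(\nabla u(\nabla X)^{-1}\big)^\top,
\]
\[
\CP=\CP(\nabla X,\nabla u,q):=\big(\BD_X(u)-q\BI\big)\CA .
\]
Note that $\Di\CA=0$ and $\CA e_2=(\pa_1X)^\perp:=(-\pa_1X_2,\pa_1X_1)$. The Lagrangian unknowns $u:=v\circ X$ and $q:=(p-x_2)\circ X$ solve
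\begin{equation}\label{eq:RTL}\tag{$RT_\ep$}
\left\{\begin{aligned}
\pa_tX=u,\quad\ep J\pa_tu-\Di\CP=0,\quad\CA:\nabla u=0&\quad\mbox{in}\quad\Om,\\
\CP e_2=X_2\CA e_2&\quad\mbox{on}\quad\Ga,\\
u=0&\quad\mbox{on}\quad\Ga_-.
\end{aligned}\right.
\end{equation}
Here $\pa_tJ=\CA:\nabla u=0$. This system makes sense whenever $J>0$, whether or not $X$ is injective. As in \cite{CCFGG2,CS}, we obtain the splash from a Lagrangian solution which eventually overlaps itself.

\begin{rema}
We comment on the mechanism and on the scope of the results.
\begin{enumerate}
\item The mode of frequency $k$ grows at a rate of order $1/|k|$. A fine detail of the surface with small slope can therefore grow out of the equilibrium in the remote past, and stay frozen while the larger scales develop. Because of the wall, a growing mode slightly compresses the surface at its crest. A small notch placed there increases the compression at its root, a smaller notch increases it again, and so on. After finitely many steps the compression is strong enough to make two tiny bumps collide.
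\item The notch and the pair of bumps are exact solutions, obtained by the complex variable method of R.W.~Hopper \cite{Hop}, S.~Richardson \cite{Ric}, and S.D.~Howison and S.~Richardson \cite{HR}; see also \cite{CHK}. The $L^1$-in-time estimates in critical Besov spaces are in the spirit of \cite{DM,DHMT}, and time reversal was used to produce growing Stokes interfaces in \cite{GGS2}. Cascades of well separated scales appear, with a different mechanism, in the work of D.~C\'ordoba and L.~Mart\'inez-Zoroa \cite{CMZ}.
\item The constant $G_0$ is not explicit, and our perturbations are special. We make no claim about generic data, large Galileo numbers or positive surface tension.
\end{enumerate}
\end{rema}

Section \ref{sec:lin} collects the linear estimates. In Section \ref{sec:small} we solve $(RT_0)$ backwards in time from data which are small in a scale invariant norm. Section \ref{sec:exact} contains the exact solutions, and they are inserted one after another in Section \ref{sec:glue}. Inertia is restored in Section \ref{sec:inertia}, where both theorems are proved.

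\section{Function spaces and linear estimates}\label{sec:lin}

The depth $b\in[\pi,2\pi]$ is fixed until Section \ref{ssec:end}, and constants may depend on it.

\subsection{Function spaces}
We write $H^s$ for the Sobolev spaces and $B^s:=B^s_{2,1}$ for the Besov spaces, on $\Om$ unless $\Ga$ is indicated. Recall from \cite{Tri} that $B^1=(L^2,H^2)_{1/2,1}$ and $B^{1/2}(\Ga)$ are algebras of continuous functions, and that the trace maps the former into the latter. Put
\[
\CV:=\{\varphi\in H^1(\Om)^2:\varphi=0\mbox{ on }\Ga_-\},\qquad\jp{y}:=(1+|y|^2)^{1/2}.
\]
For a function $h$ on $\Ga$, $\widehat h(k)$ are its Fourier coefficients and $h^\sharp:=h-\widehat h(0)$. For $0<\ell\le1$ we use
\[
\|f\|_{r,\ell}:=\sum_{j=0}^r\ell^{j-1}\|\nabla^jf\|_{L^2(\Om)},
\]
which is the $H^r$ norm of $f(\ell\,\cdot)$. Uniformly in $\ell$,
\begin{equation}\label{es:interp}
\|f\|_{L^\infty}\lesssim\|f\|_{B^1}\lesssim\|f\|_{L^2}^{1/2}\|f\|_{H^2}^{1/2}\lesssim\|f\|_{2,\ell}.
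\end{equation}
For an integer $s\ge3$, $\CO^s(K)$ denotes the open set of maps $X$ with
\[
J>0\qquad\mbox{and}\qquad\|X-\id\|_{H^s}+\|(\nabla X)^{-1}\|_{L^\infty}<K,
\]
and $\CO^s:=\bigcup_K\CO^s(K)$. A map or a vector field is \emph{symmetric} if its first component is odd in $\xi_1$ and its second component is even in $\xi_1$.

\subsection{The Stokes problem on an immersed domain}
For $X\in\CO^s$, consider
\begin{equation}\label{eq:S}
\CL_X(u,q):=\big(-\Di\CP,\ \CA:\nabla u,\ \CP e_2|_\Ga\big)=(f,g,\tau),\qquad u\in\CV .
\end{equation}
We attach to the data the functional $\Lambda(\varphi):=\int_\Om f\cdot\varphi+\int_\Ga\tau\cdot\varphi$ on $\CV$, and we also write $\tau$ for any extension of $\tau$ to $\Om$.

\begin{lemm}\label{lem:stokes}
Let $2\le r\le s$. Then $\CL_X$ is an isomorphism from $(H^r\cap\CV)\times H^{r-1}$ onto $H^{r-2}\times H^{r-1}\times H^{r-3/2}(\Ga)$. For $0<\ell\le1$,
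\begin{equation}\label{es:stokes}
\|(\nabla u,q)\|_{r-1,\ell}\le C\big(\ell^{-1}\|\Lambda\|_{\CV'}+\ell\|f\|_{r-2,\ell}+\|(g,\tau)\|_{r-1,\ell}\big).
\end{equation}
The constant $C$ depends only on $s$, on the supremum of $|\nabla X|+|(\nabla X)^{-1}|$, and on a bound for the $H^{s-1}$ norms of $(\nabla X)(\ell\,\cdot)$ on unit discs.
\end{lemm}

\begin{proof}
The weak form of the momentum equation is
\[
\frac12\int_\Om\BD_X(u):\BD_X(\varphi)\,J-\int_\Om q\,\CA:\nabla\varphi=\Lambda(\varphi),\qquad\varphi\in\CV.
\]
Lemma \ref{lem:korn} provides coercivity and the inf-sup condition. Hence \cite{GR} there is a unique weak solution, and $\|(\nabla u,q)\|_{L^2}\lesssim\|\Lambda\|_{\CV'}+\|g\|_{L^2}$.

Now dilate by $1/\ell$. The coefficients become uniformly H\"older continuous, and they are multipliers of $H^{r-1}$ because $s-1\ge2$. With frozen coefficients, \eqref{eq:S} is the Stokes system with traction or Dirichlet conditions, up to a linear change of variables. The local estimates of \cite{ADN} therefore bound the $H^{r-1}$ norm of $(\nabla u,q)$ on a small disc or half-disc by the norms of the data and the $L^2$ norm of $(\nabla u,q)$ on the doubled one. Summing the squares gives \eqref{es:stokes} for smooth $X$. The general case follows by approximation.
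\end{proof}

Let $S(X)f$ and $M(X)h$ be the velocities which correspond to the data $(f,0,0)$ and $(0,0,h\CA e_2)$. A constant $h$ is balanced by a constant pressure, so $M(X)h=M(X)h^\sharp$. By the weak formulation, $S(X)$ is self-adjoint and nonnegative on $L^2(\Om)^2$. With
\[
V(X):=M(X)(X_2|_\Ga),
\]
the system \eqref{eq:RTL} is equivalent to
\begin{equation}\label{eq:abstract}
\pa_tX+\ep S(X)(J\pa_t^2X)=V(X).
\end{equation}
By uniqueness, these operators preserve symmetry, and $V(X\circ\Phi)=V(X)\circ\Phi$ for each diffeomorphism $\Phi$ of $\ov\Om$ which is the identity on $\Ga_-$. Below, $V^{(m)}$ and $S^{(m)}$ are Fr\'echet derivatives in $X$.

\begin{lemm}\label{lem:ops}
Let $X\in\CO^s(K)$ and $2\le r\le s$. The following assertions hold, with constants which depend on $X$ only through $K$.
\begin{enumerate}
\item The operators $S(X):H^{r-2}\to H^r$ and $M(X):H^{r-3/2}(\Ga)\to H^r$, and the field $V(X)\in H^s$, are smooth functions of $X\in\CO^s(K)$ with bounded derivatives of all orders.
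\item $V^{(m)}(X)[Y_1,\dots,Y_m]$ and $S^{(m)}(X)[Y_1,\dots,Y_m]f$ are bounded in $H^2$ by the product of the norms $\|Y_i\|_{H^3}$ and, for the latter, $\|f\|_{H^1}$. In any one factor, the Sobolev index may be lowered by one.
\item Let $\|\cdot\|_{(r)}$ denote the norm of either space in Lemma \ref{lem:stokes}. If $X\in\CO^{s+1}$, then
\[
\|\CL_X^{-1}d\|_{(s+1)}\lesssim\|d\|_{(s+1)}+\|X-\id\|_{H^{s+1}}\|d\|_{(s)}.
\]
\item $|(S^{(1)}(X)[Y]f,f)_{L^2}|\lesssim\|Y\|_{H^3}\,(S(X)f,f)_{L^2}^{1/2}\,\|f\|_{L^2}$.
\end{enumerate}
\end{lemm}

\begin{proof}
The operator $\CL_X$ depends smoothly on $X$, and the derivatives of $\CL_X^{-1}$ are sums of compositions of $\CL_X^{-1}$ with derivatives of $\CL_X$. This gives (1). It also gives (2), since $H^2$ is an algebra and $H^2\cdot H^1\subset H^1$.

For (3), differentiate \eqref{eq:S} in $\xi_1$ and use Lemma \ref{lem:stokes} with $r=s$. This bounds $\pa_1(u,q)$. The momentum equation and the $\xi_2$-derivative of the divergence equation can then be solved algebraically for $\pa_2^2u$ and $\pa_2q$, because $\CA e_2\ne0$.

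For (4) we argue as in Glaeser's inequality. Let $\|Y\|_{H^3}=\|f\|_{L^2}=1$. The function $\phi(\alpha):=(S(X+\alpha Y)f,f)$ is nonnegative and bounded in $C^2$ on a fixed interval around $0$. Hence $|\phi'(0)|\le\phi(0)/\alpha+C\alpha$ for all small $\alpha>0$, and it remains to optimize in $\alpha$.
\end{proof}

Thus $\pa_tX=V(X)+S(X)f(t)$ is an ordinary differential equation in $\CO^3$ for a given $f\in L^1_tH^1$. By (3) and Gronwall's lemma, its solutions have the following \emph{persistence property}: a solution in $\CO^s$ on a compact time interval stays in $\CO^{s+1}$, provided that it starts there and $f\in L^1_tH^{s-1}$.
\smallbreak

Finally we compute $M_0:=M(\id)$. Let $h=e^{ik\xi_1}$ with $k\ne0$. Then $M_0h=(iw'/k,w)e^{ik\xi_1}$, where $w=w(\xi_2)$ satisfies
\[
(\pa_2^2-k^2)^2w=0,\quad w(-b)=w'(-b)=0,\quad(w''+k^2w)(0)=0,\quad(3w'-k^{-2}w''')(0)=1.
\]
Solving this problem, we find on $\Ga$
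\begin{equation}\label{eq:flat}
(M_0h)_2=\kappa_kh,\qquad\pa_1(M_0h)_1=-\sigma_kh,
\end{equation}
where, with $z:=|k|b$,
\[
\kappa_k=\frac{\sinh z\cosh z-z}{2|k|(\cosh^2z+z^2)},\qquad\sigma_k=\frac{z^2}{2(\cosh^2z+z^2)}.
\]
We only need three facts: $\kappa_k$ is comparable to $1/|k|$, $\sigma_k$ decays exponentially, and $\sigma_1>0$.

\section{Backward solvability of $(RT_0)$ for small critical data}\label{sec:small}

\begin{defi}
An \emph{ancient flow} is a smooth symmetric solution of $\pa_tX=V(X)$ on $]-\infty,0]$ such that $X(t)\to\id$ in $C^\infty(\ov\Om)$ as $t\to-\infty$, and
\[
\jp t\,(X_2|_\Ga)^\sharp\in L^2\big(-\infty,0;H^s(\Ga)\big)\quad\mbox{for all }s.
\]
Its \emph{stretch} is $\la_X(t):=\pa_1X_1(0,t)$. It is \emph{overlapping} if $X_1<0$ at time $0$ at some point of $]0,\pi[\times\{0\}$.
\end{defi}

An ancient flow has $J=1$. By symmetry, $\nabla X(0,t)=\mathrm{diag}(\la_X,1/\la_X)$, and so $\la_X>0$.

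\begin{prop}\label{prop:small}
There are $\eta_0,C>0$ with the following property. Let $X^0$ be smooth, symmetric and equal to the identity on $\Ga_-$. Put $h^0:=X^0_2|_\Ga$ and assume that
\begin{equation}\label{cdt:small}
\int_\Ga h^0\,\pa_1X^0_1=0,\qquad\eta:=\|\nabla X^0-\BI\|_{B^1}\le\eta_0.
\end{equation}
Then the solution of $\pa_tX=V(X)$, $X(0)=X^0$, exists on $]-\infty,0]$. As $t\to-\infty$, it converges to a symmetric diffeomorphism $X^\infty$ of $\ov\Om$, and $X\circ(X^\infty)^{-1}$ is an ancient flow. Moreover,
\begin{equation}\label{es:stretch}
\Big|\pa_1X_1^\infty(0)-\pa_1X_1^0(0)-\sum_{k\ne0}\frac{\sigma_k}{\kappa_k}\widehat{h^0}(k)\Big|\le C\eta^2 .
\end{equation}
\end{prop}

\begin{proof}
The threshold $\eta_0$ must not depend on the number of derivatives. For this reason we use, for an integer $m\ge2$ and $\delta,\theta\in]0,1]$, the norms
\[
\tn{f}:=\sum_{|\alpha|\le m}\frac{\delta^{|\alpha|}\theta^{\alpha_2}}{\alpha!}\|\pa^\alpha f\|_{B^1},\qquad
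\tn{h}_s:=\sum_{j\le m}\frac{\delta^j}{j!}\|\pa_1^jh\|_{B^s(\Ga)}.
\]
In this proof, no constant depends on $m$ or $\delta$. By Leibniz' rule, $\tn\cdot$ and $\tn\cdot_{1/2}$ are algebra norms with the same constants as $B^1$ and $B^{1/2}(\Ga)$.

\smallbreak\noindent\emph{Step 1: the stationary problem.} Let $u\in\CV$ and $q$ solve
\[
\Di(\BD(u)-q\BI+F)=0,\quad\di u=g,\qquad(\BD(u)-q\BI+F)e_2=\tau\quad\mbox{on }\Ga,
\]
and put $w:=(\nabla u,q)$. Interpolation between the weak estimate and Lemma \ref{lem:stokes} with $r=3$ yields
\[
\|w\|_{B^1}\lesssim\|(F,g)\|_{B^1}+\|\tau\|_{B^{1/2}(\Ga)},
\]
and the same bound holds for the $\xi_1$-derivatives. Moreover, the equations express $\pa_2w$ as a linear combination of $\pa_1w$ and $\nabla(F,g)$. If $\alpha_2\ge1$, the weight of $\alpha$ in $\tn\cdot$ is at most $m\theta$ times the weight of $(\alpha_1+1,\alpha_2-1)$. Taking $\theta=c/m$ with $c$ small, we can absorb these terms and obtain
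\[
\tn w\lesssim\tn{(F,g)}+\tn\tau_{1/2}.
\]
The problem which defines $M(X)h$ has this form. Its terms $F$, $g$ and $\tau-he_2$ are linear in $(w,h)$, with coefficients which are analytic in $\nabla X-\BI$ and vanish at $0$. So a Neumann series gives
\begin{equation}\label{es:M}
\tn{\nabla M_0h}\lesssim\tn h_{1/2},\qquad\tn{\nabla(M(X)-M(X'))h}\lesssim\tn{\nabla(X-X')}\,\tn h_{1/2},
\end{equation}
if $\tn{\nabla X-\BI}$ and $\tn{\nabla X'-\BI}$ are small. The same bounds hold in the plain norms of $B^1$ and $B^{1/2}(\Ga)$.

\smallbreak\noindent\emph{Step 2: the fixed point.} Choose $\delta$ so small that $\tn{\nabla X^0-\BI}\le2\eta$. For $\CV$-valued functions $G$, set
\[
\|G\|:=\int_{-\infty}^0\big(\tn{\nabla G}+(\delta t)^2\|\nabla G\|_{B^1}\big)\,dt.
\]
Let $\mathsf K$ be the Fourier multiplier with symbol $\kappa_k$, and define
\[
h(t):=e^{t\mathsf K}(h^0)^\sharp-\int_t^0e^{(t-t')\mathsf K}(G_2|_\Ga)^\sharp\,dt',\qquad X(t):=X^0-\int_t^0(M_0h+G)\,dt' .
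\]
Then $h=(X_2|_\Ga)^\sharp$ by \eqref{eq:flat}. So it suffices to find a fixed point of $G\mapsto(M(X)-M_0)h$.

On the frequencies $|k|\sim2^j$, the norm of $e^{t\mathsf K}$ in $L^2(\Ga)$ is at most $e^{ct2^{-j}}$ for $t\le0$. Furthermore,
\[
\int_{-\infty}^{t'}e^{c(t-t')2^{-j}}dt\lesssim2^j,\qquad
\int_{-\infty}^{t'}(\delta t)^2e^{c(t-t')2^{-j}}dt\lesssim2^j\big((\delta t')^2+(\delta2^j)^2\big).
\]
Summing over $j$, and using $m\ge2$ and the trace theorem, we get
\begin{equation}\label{es:L1}
\int_{-\infty}^0\big(\tn h_{1/2}+(\delta t)^2\|h\|_{B^{1/2}(\Ga)}\big)dt\lesssim\eta+\|G\|.
\end{equation}
Hence $\sup_t\tn{\nabla X-\BI}\lesssim\eta+\|G\|$. By \eqref{es:M}, our map sends the ball $\|G\|\le\eta$ into a ball of radius $C\eta^2$, with Lipschitz constant $C\eta$. For small $\eta_0$ it has a fixed point, and $\|G\|\lesssim\eta^2$.

The contributions of $G$ to $\int\nabla(M_0h+G)\,dt$ are $O(\eta^2)$ in $L^\infty$. The contribution of $e^{t\mathsf K}(h^0)^\sharp$ is given by \eqref{eq:flat}. This proves \eqref{es:stretch}.

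\smallbreak\noindent\emph{Step 3: the limit.} By uniqueness in $\CO^3$, the solution is symmetric and independent of $m$. So it is smooth and converges in $C^\infty$ to some $X^\infty$. From \eqref{es:L1} and $\|h\|_{H^s}^2\le\|h\|_{L^2}\|h\|_{H^{2s}}$ we obtain $\jp th\in L^2_tH^s(\Ga)$ for all $s$. In particular $X_2^\infty$ is constant on $\Ga$. This constant is zero by \eqref{cdt:small}, because
\[
\int_\Ga X_2\,\pa_1X_1=\int_\Om(J-1)
\]
is conserved. Thus $X^\infty$ is $C^1$-close to the identity and preserves $\Ga$ and $\Ga_-$, so it is a diffeomorphism of $\ov\Om$. Composition with its inverse preserves the equation and the decay of $(X_2|_\Ga)^\sharp$.
\end{proof}

\section{Some exact solutions in the half-plane}\label{sec:exact}

At very small scales gravity is negligible, and a detail of the surface only feels the ambient strain. We identify $\R^2$ with $\mathbb C$ and put $\Pi:=\{\operatorname{Im}\zeta<0\}$.

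\begin{defi}
Let $0<\la_*<1$. A \emph{profile on $[\la_*,\infty[$} is a family
\[
Z_\la(\zeta)=\la\zeta+\sum_j\frac{a_j(\la)}{\zeta-\zeta_j},\qquad\la\ge\la_*,
\]
with finitely many fixed poles $\zeta_j\notin\ov\Pi$ and smooth coefficients $a_j$, such that
\begin{enumerate}
\item[$(Z1)$] $Z_\la(-\ov\zeta)=-\ov{Z_\la(\zeta)}$;
\item[$(Z2)$] $Z_\la'\ne0$ on $\ov\Pi$;
\item[$(Z3)$] the numbers $\ov{a_j(\la)}\,Z_\la'(\ov{\zeta_j})$ do not depend on $\la$.
\end{enumerate}
Its \emph{size} is $\|Z_1'-1\|_{H^2(\Pi)}$.
\end{defi}

We write $f=O_*(\jp y^{-n})$ if $f$ is smooth in $(y,\la)$ and $|\nabla_y^j\pa_\la^if|\lesssim\jp y^{-n-j}$ for all $i,j$, locally uniformly in $\la$.

\begin{lemm}\label{lem:inner}
For every profile there are symmetric orientation preserving immersions $W(\cdot,\la)$ of $\ov\Pi$ and pressures $Q(\cdot,\la)$ with the following properties.
\begin{enumerate}
\item $W(\cdot,1)=Z_1$, and $W(\cdot,\la)=Z_\la$ on $\pa\Pi$.
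\item The triple $(X,u,q)=(W,\pa_\la W,Q)$ satisfies $\Di\CP=0$ and $\CA:\nabla u=0$ in $\Pi$, and $\CP e_2=0$ on $\pa\Pi$.
\item $\wt W:=W-(\la y_1,y_2/\la)=O_*(\jp y^{-1})$ and $\wt Q:=Q+2/\la=O_*(\jp y^{-2})$.
\end{enumerate}
\end{lemm}

\begin{proof}
We use Goursat's representation. For holomorphic functions $\varphi(z)$ and $\psi(z)$, the pair
\[
v=\tfrac12\big(\varphi-z\ov{\varphi'}-\ov\psi\big),\qquad p=-2\operatorname{Re}\varphi'
\]
solves the Stokes system with unit viscosity. Its traction on a curve with $n\,ds=i\,dz$ is $i\,d(\varphi+z\ov{\varphi'}+\ov\psi)$.

Let $Z^*(\zeta):=\ov{Z(\ov\zeta)}$. We apply these formulas locally, with $z=Z(\zeta)$ and
\[
\varphi=\pa_\la Z,\qquad\psi=-\pa_\la(Z^*Z')/Z'.
\]
The poles of $Z^*Z'$ in $\ov\Pi$ are simple, and their residues are the numbers in $(Z3)$. Hence $\psi$ is holomorphic on $\ov\Pi$. On the real axis $Z^*=\ov Z$, and the definition of $\psi$ becomes $\varphi+z\ov{d\varphi/dz}+\ov\psi=0$. Therefore the traction vanishes there, and $v=\pa_\la Z$ there.

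As functions of $\zeta$, we have $\varphi=\zeta+O_*(\jp\zeta^{-1})$ and $\psi=-2\zeta+O_*(\jp\zeta^{-1})$. It follows that $v=\ov\zeta+O_*(\jp\zeta^{-1})$ and $p=-2/\la+O_*(\jp\zeta^{-2})$. Let $\zeta(y,\la)$, with $\zeta(y,1)=y$, be the flow of the vector field
\[
(v-\pa_\la Z)/Z'=(\ov\zeta-\zeta)/\la+O_*(\jp\zeta^{-1}).
\]
This field vanishes on $\pa\Pi$. Duhamel's formula and its derivatives in $y$ show that $\zeta(y,\la)=(y_1,y_2/\la^2)+O_*(\jp y^{-1})$. Set $W:=Z\circ\zeta$ and $Q:=p\circ\zeta$. Then $\pa_\la W=v\circ\zeta$, and all the assertions follow.
\end{proof}

We need two profiles. The first one is a notch, at whose root a compression is amplified.

\begin{lemm}\label{lem:notch}
Let $0<\la_0<1$. For every small $\eta>0$ there is a profile on $[\la_0,\infty[$, of size comparable to $\eta$, such that
\[
Z_\la'(0)/Z_1'(0)=\la-\eta(\la^{-1}-\la)+O(\eta^2)\qquad\mbox{uniformly for }\la_0\le\la\le1.
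\]
\end{lemm}

\begin{proof}
Take $Z_\la=\la\zeta+a/(\zeta-i)$ with $a:=2(\sqrt{\la^2-\eta}-\la)$ and $\eta<\la_0^2/2$. Then $aZ'_\la(-i)=a(\la+a/4)=-\eta$, and $|Z_\la'-\la|\le|a|<\la$ on $\ov\Pi$. Finally, $Z_\la'(0)=\la+a=\la-\eta/\la+O(\eta^2)$.
\end{proof}

The second profile consists of two bumps, which become overlapping lobes under a strong compression.

\begin{lemm}\label{lem:lobes}
There are profiles of arbitrarily small positive size, each defined on some interval $[\la_*,\infty[$, such that $\operatorname{Re}Z_{\la_*}(y_*)<0$ for some real $y_*>0$.
\end{lemm}

\begin{proof}
Let $R$ be large and $\zeta_0:=R+i$. For $\la\ge1/(4R)$ consider
\[
Z_\la=\la\zeta+\frac a{\zeta-\zeta_0}+\frac{\ov a}{\zeta+\ov{\zeta_0}} .
\]
Then $(Z1)$ holds. Condition $(Z3)$ holds at both poles if
\begin{equation}\label{eq:a}
\la a+|a|^2/4-\theta a^2=1,\qquad\theta:=1/(4\zeta_0^2).
\end{equation}
Let $a_0\in]0,2[$ solve $\la a_0+a_0^2/4=1$. Given $a$, define $a^+$ by $\operatorname{Im}a^+:=\operatorname{Im}(\theta a^2)/\la$, with $\operatorname{Re}a^+$ the positive root of
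\[
\la x+x^2/4=1+\operatorname{Re}(\theta a^2)-(\operatorname{Im}a)^2/4 .
\]
Note that $|\theta|\le1/(4R^2)$ and $|\theta|/\la\le1/R$. Hence $a\mapsto a^+$ maps the disc $|a-a_0|\le3a_0/R$ into itself, with Lipschitz constant $O(1/R)$. So \eqref{eq:a} has a solution $a=a_0(1+O(1/R))$, which is smooth in $\la$.

Suppose that $Z_\la'(\zeta)=0$ for some $\zeta\in\ov\Pi$. By $(Z1)$ we may assume $\operatorname{Re}\zeta\ge0$. Then $|\zeta+\ov{\zeta_0}|\ge R$, and therefore $a/(\zeta-\zeta_0)^2=\la(1+O(1/R))$. This gives
\[
\zeta-\zeta_0=\pm\sqrt{a_0/\la}\,\big(1+O(1/R)\big).
\]
Since $a_0/\la\le8R$, we get $|\operatorname{Im}(\zeta-\zeta_0)|\lesssim R^{-1/2}$. This contradicts $\operatorname{Im}(\zeta-\zeta_0)\le-1$, and so $(Z2)$ holds.

For $\la=1/(4R)$ and $R\to\infty$, we have $a\to2$ and $\operatorname{Re}Z_\la(R-1)\to\frac14-1$. Fix a large $R$. For small $\gamma>0$, the family $\gamma Z_{\la/\gamma}$ is a profile on $[\gamma/(4R),\infty[$ of size $O(\gamma^2)$. It has the required property with $y_*=R-1$.
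\end{proof}

\section{An overlapping solution of $(RT_0)$}\label{sec:glue}

\subsection{Reduction to an insertion result}
The next proposition places a tiny copy of a profile at the origin of a given ancient flow.

\begin{prop}\label{prop:insert}
There are $\eta_1,C>0$, depending only on $b$, with the following property. Let $X^o$ be an ancient flow whose stretch $\la(t)$ satisfies $\la(t)\ge\la(0)=:\la_*$ for all $t\le0$, where $\la_*<1$. Let $Z$ be a profile on $[\la_*,\infty[$ of size $\eta\in]0,\eta_1]$. Then there is an ancient flow $X^\natural$ with
\begin{equation}\label{es:insert}
\big|\la_{X^\natural}(0)-Z'_{\la_*}(0)/Z_1'(0)\big|\le C\eta^2|Z_{\la_*}'(0)| .
\end{equation}
If $\operatorname{Re}Z_{\la_*}(y_*)<0$ for some $y_*>0$, then $X^\natural$ can be chosen to be overlapping.
\end{prop}

We postpone the proof and first draw the conclusion.

\begin{theo}\label{thm:overlap}
There exists an overlapping ancient flow.
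\end{theo}

\begin{proof}
Let $\la_0\ge0$ be the infimum of $\la_X(0)$ over all ancient flows. Apply Proposition \ref{prop:small} to
\[
X^0=\id+\eta(1+\xi_2/b)\cos\xi_1\,e_2
\]
with a small $\eta>0$. By \eqref{es:stretch}, the resulting ancient flow has stretch $(1+\eta\sigma_1/\kappa_1+O(\eta^2))^{-1}$ at time $0$. Hence $\la_0<1$.

Every $\la_*\in]\la_0,1[$ occurs in Proposition \ref{prop:insert}. Indeed, take an ancient flow with $\la_X(0)<\la_*$. Its stretch tends to $1$ at $-\infty$, so there is a first time at which the stretch equals $\la_*$. We translate this time to $0$.

Suppose that $\la_0>0$. Inserting the profile of Lemma \ref{lem:notch}, we find
\[
\la_0\le\la_*-\eta(\la_*^{-1}-\la_*)+C\eta^2
\]
for all small $\eta$, uniformly in $\la_*\in]\la_0,1[$. Letting $\la_*\to\la_0$ gives $\la_0^{-1}-\la_0\le C\eta$, which is false for small $\eta$.

Therefore $\la_0=0$, and we may insert a profile from Lemma \ref{lem:lobes} of size at most $\eta_1$.
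\end{proof}

\subsection{Proof of Proposition \ref{prop:insert}}
We shall choose first a large time $T$ and then a small length $\ell$. Until the last step, constants may depend on $X^o$, $Z$ and $T$, but not on $\ell$.

Let $u^o$ and $q^o$ be the velocity and the pressure of $X^o$, and let $p^o:=q^o+X^o_2$. Take a radial cut-off function $\chi$ supported in $|\xi|<1$ and equal to $1$ for $|\xi|\le1/2$. With $y:=\xi/\ell$ and the functions of Lemma \ref{lem:inner}, define for $-T\le t\le0$
\[
X^a:=X^o+\ell\chi\wt W(y,\la(t)),\quad u^a:=\pa_tX^a,\quad p^a:=p^o+\chi\dot\la\,\wt Q(y,\la(t)),\quad q^a:=p^a-X^a_2 .
\]
We have $\nabla X^a=\nabla W+O(\ell^{1/2})$ for $|\xi|\le\ell^{1/2}$, and $\nabla X^a=\nabla X^o+O(\ell)$ elsewhere. So $\nabla X^a$ has a positive determinant and a uniformly bounded inverse. Moreover, $\ell^j\nabla^j(\nabla X^a,\nabla u^a,q^a)$ is bounded for every $j$.

\subsubsection*{\underline{Bound of the residual}}
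Put
\[
w^o:=(\nabla X^o,\nabla u^o,p^o),\qquad w^i:=(\nabla_y\wt W,\dot\la\nabla_y\pa_\la\wt W,\dot\la\wt Q).
\]
Since $\Di(X_2\CA)=Je_2$, the outer flow satisfies $-\Di\CP(w^o)=e_2$ in $\Om$ and $\CP(w^o)e_2=0$ on $\Ga$. By symmetry and this boundary condition,
\[
w^o(0)=\big(\mathrm{diag}(\la,\la^{-1}),\ \dot\la\,\mathrm{diag}(1,-\la^{-2}),\ -2\dot\la/\la\big).
\]
Thus $w^o(0)+w^i=(\nabla_yW,\dot\la\nabla_y\pa_\la W,\dot\la Q)$. By Lemma \ref{lem:inner}, the tensor
\[
\CP^i:=\CP(w^o(0)+w^i)-\CP(w^o(0))
\]
is divergence free, satisfies $\CP^ie_2=0$ on $\Ga$, and is $O(\jp y^{-2})$ together with its $y$-derivatives. Define $E$ and $E'$ by
\[
\CP(\nabla X^a,\nabla u^a,p^a)=\CP(w^o)+\chi\CP^i+E,\qquad E':=\CA^a:\nabla u^a .
\]
For $|\xi|\le1/2$, $E$ is the second difference of $\CP$ with increments $w^o(\xi)-w^o(0)=O(|\xi|)$ and $w^i=O(\jp y^{-2})$. The same is true for $E'$, with $\CA:\nabla u$ in place of $\CP$. For $|\xi|\ge1/2$, both are $O(\ell^2)$ with all their derivatives. Consequently
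\[
\CL_{X^a}(u^a,q^a)=(f-\Di E,\ E',\ X^a_2\CA^ae_2+Ee_2),\qquad f:=(1-J^a)e_2-\CP^i\nabla\chi,
\]
where $E$, $E'$ and $f$ are supported in $|\xi|\le1$ and
\[
\ell^j|\nabla^j(E,E')|\lesssim\ell\jp y^{-1},\qquad\ell^j|\nabla^jf|\lesssim\jp y^{-2}.
\]
The functional attached to the error is $\varphi\mapsto\int_\Om(E:\nabla\varphi+f\cdot\varphi)$, and $\CV\subset L^4$. So the error contributes at most
\begin{equation}\label{es:res}
C\big(\|(E,E')\|_{2,\ell}+\ell\|f\|_{1,\ell}+\ell^{-1}\|f\|_{L^{4/3}}\big)\lesssim\ell|\log\ell|^{1/2}+\ell+\ell^{1/2}\lesssim\ell^{1/2}
\end{equation}
to the right-hand side of \eqref{es:stokes} with $r=3$.

\subsubsection*{\underline{Stability}}
Let $X=X^a+Y$, where $Y\in\CV$ and $\|\nabla Y\|_{2,\ell}\le c$ for a small $c$. By \eqref{es:interp}, Lemma \ref{lem:stokes} applies to $X$ with $s=3$ and a constant independent of $\ell$. We have
\[
(\CL_X-\CL_{X^a})(u^a,q^a)=(-\Di F,F',Fe_2)\qquad\mbox{with}\qquad\|(F,F')\|_{2,\ell}\lesssim\|\nabla Y\|_{2,\ell}.
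\]
The boundary datum changes by
\[
\tau:=X_2\CA e_2-X_2^a\CA^ae_2=Y_2\CA e_2+X_2^a(\pa_1Y)^\perp .
\]
Poincar\'e's inequality gives $\|\tau\|_{2,\ell}\lesssim\|\nabla Y\|_{2,\ell}$. Since $X^a_2$ is uniformly Lipschitz, we also have
\[
\|\tau\|_{H^{-1/2}(\Ga)}\lesssim\|Y\|_{H^1}\lesssim\ell\|\nabla Y\|_{2,\ell}.
\]
Together with \eqref{es:res} and \eqref{es:stokes}, these bounds imply
\begin{equation}\label{es:stab}
\|\nabla(V(X^a+Y)-u^a)\|_{2,\ell}\lesssim\|\nabla Y\|_{2,\ell}+\ell^{1/2}.
\end{equation}

We now adjust the volume. We have $\int_\Ga X_2^o\pa_1X_1^o=0$ and $\|X^a-X^o\|_{L^1(\Ga)}\lesssim\ell^2|\log\ell|$. After an integration by parts, this gives $|\int_\Ga X_2^a\pa_1X_1^a|\lesssim\ell^2|\log\ell|$. So there is $c_\ell=O(\ell^2|\log\ell|)$ such that
\[
X^0:=X^a(-T)+c_\ell(1+\xi_2/b)e_2
\]
satisfies the first condition in \eqref{cdt:small}. Solve $\pa_tX=V(X)$ with $X(-T)=X^0$. By \eqref{es:stab} and Gronwall's lemma, for small $\ell$ the solution exists on $[-T,0]$ and
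\begin{equation}\label{es:close}
\|\nabla(X-X^a)\|_{L^\infty}\lesssim\|\nabla(X-X^a)\|_{2,\ell}\lesssim\ell^{1/2}.
\end{equation}
It is symmetric, and it is smooth by the persistence property.

\subsubsection*{\underline{Extension to the remote past}}
From now on, $C$ depends only on $b$. By \eqref{es:interp},
\[
\limsup_{\ell\to0}\|\nabla X^0-\BI\|_{B^1}\le\|\nabla X^o(-T)-\BI\|_{B^1}+C\|\nabla\wt W(\cdot,\la(-T))\|_{H^2(\Pi)} .
\]
As $T\to\infty$, we have $X^o(-T)\to\id$ and $\la(-T)\to1$. Also, $\wt W(\zeta,1)=Z_1(\zeta)-\zeta$ and $\pa_1X_1^0(0)=Z'_{\la(-T)}(0)$. Hence we can fix $T$ so that, for all small $\ell$,
\[
\|\nabla X^0-\BI\|_{B^1}\le C\eta,\qquad\|X^0_2\|_{L^\infty(\Ga)}+|\pa_1X_1^0(0)-Z_1'(0)|\le\eta^2 .
\]
If $\eta_1$ is small, Proposition \ref{prop:small} extends $X$ to $]-\infty,-T]$, and $X^\natural:=X\circ(X^\infty)^{-1}$ is an ancient flow on $]-\infty,0]$. Since $\sum_k\sigma_k/\kappa_k<\infty$, \eqref{es:stretch} gives
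\[
|\pa_1X_1^\infty(0)-Z_1'(0)|\le C\eta^2.
\]
Now $\la_{X^\natural}(0)=\pa_1X_1(0,0)/\pa_1X^\infty_1(0)$, and the numerator tends to $Z'_{\la_*}(0)\ne0$ as $\ell\to0$, by \eqref{es:close}. Since $|Z_1'(0)-1|\le C\eta$, this proves \eqref{es:insert}.

Finally, integrate \eqref{es:close} along $\Ga$ from the origin, where $X_1=0$. At time $0$ we obtain
\[
\ell^{-1}X_1(\ell y_*,0)\to\operatorname{Re}Z_{\la_*}(y_*)\qquad\mbox{as }\ell\to0.
\]
The last assertion follows, because $X^\infty$ preserves $]0,\pi[\times\{0\}$.\qed

\section{Solvability of \eqref{eq:RTL} on the negative half-line}\label{sec:inertia}

\subsection{Reduction and strategy}
Let $\ov X$ be an overlapping ancient flow and let $\ov u:=\pa_t\ov X$. To obtain a threshold which is uniform in the depth, we allow the flat limit $X_\beta:=(\xi_1,\beta\xi_2)$ with $\beta$ close to $1$. We solve
\begin{equation}\label{eq:NS}
u+\ep S(X)\pa_tu=V(X),\qquad X=X_\beta+Iu,\qquad Iu(t):=\int_{-\infty}^tu\,dt' .
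\end{equation}
Put $h_u:=((Iu)_2|_\Ga)^\sharp$, so that $V(X)=M(X)h_u$. We use the norms
\[
[u]_s:=\|\jp tu\|_{L^2(-\infty,0;H^s)},\qquad\|u\|_{\CX^s}:=[u]_s+\|\jp th_u\|_{L^2(-\infty,0;H^{s-3/2}(\Ga))}.
\]
Note that $\sup_t\|Iu\|_{H^s}\lesssim[u]_s$. All vector fields in this section are symmetric. By the definition of an ancient flow and Lemma \ref{lem:ops}(1), we have $\ov u\in\CX^s$ and $[\pa_t^j\ov u]_s<\infty$ for all $j$ and $s$.

\begin{prop}\label{prop:NS}
For every small $r>0$ there is $\ep_0>0$ such that, if $0<\ep\le\ep_0$ and $|\beta-1|\le\ep_0$, then \eqref{eq:NS} has a solution with $\|u-\ov u\|_{\CX^4}\le r$ and $[\pa_t^ju]_s<\infty$ for all $j$ and $s$.
\end{prop}

The proof has three parts. We first invert the linearization of the problem without inertia. We then treat the singular term $\ep S(X)\pa_t$ by an energy estimate, which gives a solution that is smooth in time with values in $H^4$. Finally we prove that it is smooth in space.

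\subsection{The linearized problem}
Set
\[
\CD v:=V^{(1)}(\ov X)[Iv]=M(\ov X)h_v+M^{(1)}(\ov X)[Iv]h_{\ov u}.
\]
By Lemma \ref{lem:ops} and Leibniz' rule,
\begin{equation}\label{es:D}
[\pa_t^j\CD v]_s\le C_j\sum_{i<j}[\pa_t^iv]_s\qquad\mbox{for }j\ge1\mbox{ and }s\in\{2,4\}.
\end{equation}
The rates $\kappa_k$ accumulate at $0$, so prescribing $h_v$ at a fixed time would cost derivatives. We prescribe instead its $k$-th mode at time $-|k|$.

\begin{lemm}\label{lem:right}
\begin{enumerate}
\item Let $s\ge4$ and $1/2\le\beta\le2$. There is a linear map $\CR_\beta$, independent of $s$, such that $v=\CR_\beta G$ satisfies
\[
v=M(X_\beta)h_v+G,\qquad\|v\|_{\CX^s}\lesssim[G]_s,\qquad\widehat{h_v}(k,-|k|)=0\quad\mbox{for all }k.
\]
\item There is a linear map $\CR$ such that $v=\CR G$ satisfies
\[
v=\CD v+G,\qquad\|v\|_{\CX^4}\lesssim[G]_4,\qquad\widehat{h_v}(k,-|k|)=0\quad\mbox{for large }|k|.
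\]
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Let $\kappa_k$ correspond to the depth $\beta b$, and let $G_k$ be the Fourier coefficients of $G_2|_\Ga$. For $k\ne0$ put
\[
\widehat h(k,t):=\int_{-|k|}^te^{\kappa_k(t-t')}G_k(t')\,dt'.
\]
We claim that $|k|^{-1}\|\jp t\widehat h(k)\|_{L^2_t}\lesssim\|\jp tG_k\|_{L^2_t}$. For $t\ge-|k|$ we have $\jp t\lesssim|k|$ and $|\widehat h(k,t)|\lesssim\int_{-\infty}^t|G_k|$, and Hardy's inequality applies. For $t\le t'\le-|k|$ we have $\jp t\le\jp{t'}(1+|t-t'|/|k|)$, and Young's inequality applies. This proves the claim.

Set $v:=M(X_\beta)h+G$. Then $\pa_th=(v_2|_\Ga)^\sharp$, and each mode of $h$ vanishes at $-\infty$. So $h=h_v$, and the estimate follows from the claim.

(2) Let $\CD_1v:=\CD v-M_0h_v$. At each time,
\[
\|\CD_1v\|_{H^4}\lesssim\|\ov X-\id\|_{H^4}\|h_v\|_{H^{5/2}(\Ga)}+\|Iv\|_{H^4}\|h_{\ov u}\|_{H^{5/2}(\Ga)}.
\]
Hence $\mathbf 1_{\{t\le-T\}}\CD_1\CR_1$ has norm at most $1/2$ with respect to $[\,\cdot\,]_4$ if $T$ is large. A Neumann series solves $v=\CD v+G$ on $]-\infty,-T]$. On $[-T,0]$ this equation is a linear differential equation for $Iv$ in $H^4$, which we solve forwards.
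\end{proof}

\subsection{A priori estimates and the fixed point}
Let $\omega_n(t):=\jp t\,e^{-n^2\arctan t}$. On $]-\infty,0]$, this weight is decreasing and comparable to $\jp t$. Let $\CK$ be the set of all $u$ such that
\begin{equation}\label{eq:K}
\|u-\ov u\|_{\CX^4}\le r,\qquad\|\omega_n\pa_t^{n-1}u\|_{L^2_tH^2}\le R_n,\qquad[\pa_t^{n-2}u]_4\le R_n'\qquad(n\ge3).
\end{equation}
The radii $R_n$ and $R_n'$ are chosen below, always so large that $\ov u\in\CK$. If $r$ and $|\beta-1|$ are small, then $X=X_\beta+Iu$ stays in a fixed set $\CO^4(K)$ for $u\in\CK$, and it is smooth in time. We abbreviate $S:=S(X(t))$ and $V:=V(X(t))$, and define $z$ and $u^+$ by
\begin{equation}\label{eq:map}
z+\ep S\pa_tz=V,\qquad u^+:=\ov u+\CR\big(z-\ov u-\CD(u-\ov u)\big).
\end{equation}
Then
\begin{equation}\label{eq:uplus}
u^+=z+\CD(u^+-u),
\end{equation}
so a fixed point of $u\mapsto u^+$ solves \eqref{eq:NS}. We first derive a priori bounds for $z$, and justify its existence afterwards.

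\subsubsection*{\underline{The energy inequality}}
Let $\dot S:=\pa_tS=S^{(1)}(X)[u]$, let $n\ge0$, and suppose that
\[
w+\ep S\pa_tw+n\ep\dot Sw=F .
\]
Take the inner product with $\omega_n^2w$ and integrate by parts in time. The boundary term at $t=0$ is nonnegative, so
\[
\|\omega_nw\|_{L^2_tL^2}^2-\ep\int\omega_n\omega_n'(Sw,w)+\ep(n-\tfrac12)\int\omega_n^2(\dot Sw,w)\le\int\omega_n^2(F,w).
\]
We have $-\omega_n'/\omega_n\ge n^2\jp t^{-2}$, and $\|u(t)\|_{H^4}\le C\jp t^{-1}$ with $C=C(R_3')$. For $n\ge1$, Lemma \ref{lem:ops}(4) gives
\[
\ep n|(\dot Sw,w)|\le\tfrac12\|w\|_{L^2}^2+C\ep^2n^2\jp t^{-2}(Sw,w).
\]
For $n=0$ we only use that $\dot S$ is bounded on $L^2$. Therefore, if $\ep$ is small in terms of $R_3'$, then for every $n\ge0$
\begin{equation}\label{es:energy}
\|\omega_nw\|_{L^2_tL^2}\le2\|\omega_nF\|_{L^2_tL^2}.
\end{equation}

\subsubsection*{\underline{Bounds for the products}}
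Differentiating the equation for $z$, we obtain
\begin{equation}\label{eq:zj}
\pa_t^jz+\ep S\pa_t^{j+1}z=\pa_t^jV-\ep C_j,\qquad C_j:=\pa_t^j(S\pa_tz)-S\pa_t^{j+1}z .
\end{equation}
Assign the \emph{order} $i+1$ to $\pa_t^iu$, and the order $i$ to $\pa_t^iz$. For $j\ge1$, $\pa_t^jV$ is a sum of terms $V^{(m)}[\pa_t^{i_1}u,\dots,\pa_t^{i_m}u]$ of total order $j$. Similarly, $C_j$ is a sum of terms $S^{(m)}[\pa_t^{i_1}u,\dots,\pa_t^{i_m}u]\pa_t^iz$ of total order $j+1$, with $m,i\ge1$. Set
\[
\CN_n(u):=\sum_{j\le n-2}[\pa_t^ju]_4+[\pa_t^{n-1}u]_2,\qquad\CN_n'(z):=\CN_n(z)+[\pa_t^nz]_0 .
\]
Recall from \cite{LM} that $L^2_tH^{s+2}\cap H^1_tH^s\subset L^\infty_tH^{s+1}$. Hence $\CN_n(u)$ and $\CN_n'(z)$ control the factors, with the weight $\jp t$, in the following spaces:
\[
\begin{array}{c|c|c}
\mbox{order}&\mbox{derivative of }u&\mbox{derivative of }z\\\hline
\le n&L^2_tH^2&L^2_tL^2\\
\le n-1&L^2_tH^4\cap L^\infty_tH^3&L^2_tH^2\cap L^\infty_tH^1\\
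\le n-2&L^\infty_tH^4&L^\infty_tH^2
\end{array}
\]
Put a factor of highest order in $L^2_t$ and the other factors in $L_t^\infty$. By Lemma \ref{lem:ops}(1) and (2), $\CN_n(u)$ and $\CN'_n(z)$ then control
\begin{enumerate}
\item[(a)] the norm $[\,\cdot\,]_2$ of each term of total order at most $2n-1$ whose factors have order at most $n$;
\item[(b)] the norm $[\,\cdot\,]_4$ of each term of total order at most $2n-3$ whose factors have order at most $n-1$.
\end{enumerate}
For the terms of $C_j$, these bounds are linear in $\CN_n'(z)$.

\subsubsection*{\underline{The lowest level}}
We have $[V]_4\lesssim\|u\|_{\CX^4}$. Use \eqref{eq:zj} directly for $j\le2$, and together with \eqref{es:energy} for $j=3$. By (a) and (b) with $n=3$, we get $\CN_3'(z)\le C+C\ep\CN_3'(z)$ with $C=C(R_3,R_3')$. So, for small $\ep$,
\begin{equation}\label{es:low}
\CN_3'(z)\le C(R_3,R_3'),\qquad\CN_3(z-V)\le C(R_3,R_3')\,\ep\le r^2.
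\end{equation}
With $v:=u-\ov u$, we have
\[
V-\ov u-\CD v=\big(M(X)-M(\ov X)\big)h_v+\big(M(X)-M(\ov X)-M^{(1)}(\ov X)[Iv]\big)h_{\ov u}.
\]
The norm $[\,\cdot\,]_4$ of the right-hand side is $O(r^2+|\beta-1|)$. Hence
\[
\|u^+-\ov u\|_{\CX^4}\le C(r^2+|\beta-1|)\le r
\]
if $r$ is small and $|\beta-1|\le r^2$.

Next, $[\pa_tV]_4\le C$ independently of the radii, and $[\pa_t^2V]_2\le C(R_3')$. In view of \eqref{eq:uplus}, \eqref{es:D} and \eqref{es:low}, we can choose first $R_3'$, then $R_3$, and then the bound on $\ep$, so that $u^+$ satisfies \eqref{eq:K} for $n=3$.

\subsubsection*{\underline{The higher levels}}
Let $n\ge4$. Assume that the radii of index less than $n$ are fixed, that $u^+$ obeys the corresponding bounds, and that $\CN'_{n-1}(z)$ is bounded in terms of them. We write $K_n$ for constants which depend only on $n$ and these radii. Equation \eqref{eq:zj} with $j=n$ reads
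\[
(1+\ep S\pa_t+n\ep\dot S)\pa_t^nz=V^{(1)}[\pa_t^{n-1}u]-\ep S^{(1)}[\pa_t^{n-1}u]\pa_tz+F_n .
\]
All factors in $F_n$ have order at most $n-1$, and the total order is at most $n+1\le2(n-1)-1$. So $[F_n]_2\le K_n$ by (a). Now \eqref{es:energy}, \eqref{es:low} and Lemma \ref{lem:ops}(2) give
\[
\|\omega_n\pa_t^nz\|_{L^2_tL^2}\le C_*R_n+K_n,
\]
where $C_*$ does not depend on $n$. Use \eqref{eq:zj} with $j=n-1$ and $j=n-2$, together with (a) and (b) at level $n-1$. After enlarging $C_*$, we get
\[
\|\omega_n\pa_t^{n-1}z\|_{L^2_tH^2}\le C_*\ep R_n+K_n,\qquad[\pa_t^{n-2}z]_4\le K_n(1+R_n).
\]
By \eqref{eq:uplus} and \eqref{es:D}, the same bounds hold for $u^+$. We impose $C_*\ep\le1/2$, a condition independent of $n$. Taking $R_n\ge2K_n$ and $R_n'\ge K_n(1+R_n)$ closes the induction. Hence $u^+\in\CK$.

\subsubsection*{\underline{Existence of $z$ and of a fixed point}}
Replace $S$ by $S+\nu$ with $\nu\in]0,1]$. Also replace $V$ by $\chi_0(\nu t)V$, where $\chi_0$ is a smooth compactly supported function with $0\le\chi_0\le1$ and $\chi_0=1$ near $0$. The operator $S+\nu$ is invertible on $H^4$, since $S$ is compact there and nonnegative on $L^2$. So the equation for $z$ becomes a linear differential equation in $H^4$. It has a smooth solution which vanishes near $t=-\infty$.

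All the bounds above hold uniformly in $\nu$. Indeed, $\nu$ contributes with the good sign in the proof of \eqref{es:energy}. Where \eqref{eq:zj} is used directly, $\pa_t^jz$ is replaced by $(1+\ep\nu\pa_t)\pa_t^jz$, and $(1+\ep\nu\pa_t)^{-1}$ has norm at most $1$ on $L^2_tH^s$ with any decreasing weight. The derivatives of the cut-off only add terms of lower order. A weak limit as $\nu\to0$ solves the equation for $z$, and the second bound in \eqref{es:low} is then read off from \eqref{eq:zj}. This solution is unique by \eqref{es:energy} with $n=0$.

The set $\CK$ is convex, closed and bounded in the separable Hilbert space $\CX^4$. So it is compact and metrizable in the weak topology. Let $u_m\rightharpoonup u$ in $\CK$. Then $X_m(t)\to X(t)$ in $H^3$ for every $t$, so that $S(X_m(t))\to S(X(t))$ in the operator norm of $L^2$, and $V(X_m(t))\to V(X(t))$. By uniqueness, $z_m\rightharpoonup z$. Since $\CD$ and $\CR$ are bounded and linear, $u_m^+\rightharpoonup u^+$. The Schauder--Tychonoff theorem now yields a solution $u\in\CK$ of \eqref{eq:NS}.

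\subsection{Regularity in space}
It remains to show that $u\in\CX^s$ implies $u\in\CX^{s+1}$ for $s\ge4$. All the bounds $[\pa_t^ju]_s<\infty$ then follow by interpolation with \eqref{eq:K}.

The same interpolation shows that $f:=-\ep\pa_tu$ satisfies $[f]_{s-1}<\infty$. We regard $f$ as given. For a field $v$, put $X^v:=X_\beta+Iv$ and
\[
G(v):=\big(M(X^v)-M(X_\beta)\big)h_v+S(X^v)f .
\]
Then $u=M(X_\beta)h_u+G(u)$. We restrict all norms to $]-\infty,-T]$ and extend $G(v)$ by zero to $]-T,0]$. By taking $T$ large, we can make $\|u\|_{\CX^s}$ and $[f]_{s-1}$ as small as we wish.

On $]-\infty,-T]$, the field $u^{\rm h}:=u-\CR_\beta G(u)$ solves the homogeneous flat problem. Therefore
\[
u^{\rm h}=M(X_\beta)\sum_{k\ne0}c_ke^{\kappa_kt}e^{ik\xi_1}.
\]
Since $u-\ov u$ lies in the range of $\CR$, Lemma \ref{lem:right} gives $c_k=e^{\kappa_k|k|}\,\widehat{h_{\ov u}}(k,-|k|)$ for large $|k|$. These numbers decay faster than any power of $|k|$, because $h_{\ov u}$ is bounded in $C^\infty(\Ga)$. Hence $u^{\rm h}\in\CX^{s+1}$.

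By Lemma \ref{lem:ops}(1), the map $v\mapsto u^{\rm h}+\CR_\beta G(v)$ has Lipschitz constant at most $1/2$ on the ball $\|v-u\|_{\CX^s}\le\|u\|_{\CX^s}$. It fixes $u$, so its iterates starting from $0$ stay in this ball and converge to $u$. Moreover, Lemma \ref{lem:ops}(3), the resolvent identity for $\CL_{X^v}^{-1}-\CL_{X_\beta}^{-1}$ and the product rule give
\[
[G(v)]_{s+1}\lesssim\big(\|v\|_{\CX^s}+[f]_{s-1}\big)\|v\|_{\CX^{s+1}}+[f]_{s-1}.
\]
So the iterates are bounded in $\CX^{s+1}$, and $u\in\CX^{s+1}$ on $]-\infty,-T]$. The persistence property extends this to $[-T,0]$. Proposition \ref{prop:NS} is proved.\qed

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:stokes}}\label{ssec:end}
Let $u$ and $X$ be given by Proposition \ref{prop:NS}. By \eqref{eq:NS}, $u$ vanishes on $\Ga_-$ and $\pa_tJ=\CA:\nabla u=0$, so that $J=\beta$. Thus $X$ solves \eqref{eq:abstract} with $\ep/\beta$ in place of $\ep$. As $t\to-\infty$, $X\to X_\beta$ and $u\to0$ in $C^\infty$, and the limit is the flat layer of depth $\beta b$.

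If $r$ is small, then at time $0$ we still have $X_1<0$ somewhere on $]0,\pi[\times\{0\}$. By symmetry and periodicity, $X_1=\pi$ at $(\pi,0)$. So $X_1$ vanishes at some point $(\xi_1,0)$ with $0<\xi_1<\pi$, and the two points $(\pm\xi_1,0)$ have the same image. Thus $X(0)$ is not injective.

Embeddings of $\ov\Om$ form an open set in $C^1$, and $X(t)$ is an embedding near $t=-\infty$. Hence there is a first time $T_*\le0$ at which $X$ is not injective. For $t<T_*$, the maps $X(t)\circ X_\beta^{-1}$ define a regular solution of \eqref{eq:RT} in the units of \eqref{eq:param}. By connectedness, its free surface lies in $\{x_2>-\beta b\}$.

Let $\xi\ne\xi'$ have the same image $x$ at time $T_*$. Suppose that $\xi\in\Om$. For $t$ close to $T_*$, the image of a small disc around $\xi$ contains a fixed neighbourhood of $x$. Hence it contains $X(\xi',t)$ for some $t<T_*$, which is impossible. If $\xi\in\Ga_-$, the same argument applies with a half-disc and a neighbourhood of $x$ in $\{x_2\ge-\beta b\}$. So both points lie on $\Ga$, and the solution ends in a splash at $T_*$. We translate this time to $0$.

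We have shown that every $b\in[\pi,2\pi]$ has a neighbourhood of depths for which the conclusion holds for all $\ep$ below a common threshold. Finitely many of these neighbourhoods cover $[\pi,2\pi]$. Let $G_0$ be the smallest of their thresholds. Then Theorem \ref{thm:main} follows from \eqref{eq:param}. Applying the same argument to $\ov X$ itself proves Theorem \ref{thm:stokes}.\qed

\begin{appendix}
\section{A technical lemma}
The Jacobians in Section \ref{sec:glue} are bounded but not equicontinuous, and the maps need not be injective. We therefore check that the constants in the inequalities of Korn and Ne\v cas are uniform. The passage through a weighted Poincar\'e inequality follows \cite{KO}.

\begin{lemm}\label{lem:korn}
Let $X\in\CO^3$ satisfy $|\nabla X|+|(\nabla X)^{-1}|\le K$. Then, for $u\in\CV$ and $q\in L^2(\Om)$,
\[
\|u\|_{H^1}\le C\|\BD_X(u)\|_{L^2},\qquad\|q\|_{L^2}\le C\sup_{\varphi\in\CV}\frac{\int_\Om q\,\CA:\nabla\varphi}{\|\nabla\varphi\|_{L^2}},
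\]
where $C$ depends only on $K$ and $b$.
\end{lemm}

\begin{proof}
For an open set $D\subset\Om$, let $N_D(q)$ be the above supremum taken over $\varphi\in H^1_0(D)^2$. We first show that
\begin{equation}\label{es:necas}
\inf_{c\in\R}\|q-c\|_{L^2(\Om)}\lesssim N_\Om(q).
\end{equation}
Let $\varrho$ be the distance to $\pa\Om$, and let $c_0=c_0(K,b)$ be small. Given $\xi\in\Om$, lifting of radii shows that $X$ has a $K$-Lipschitz local inverse on the disc with centre $X(\xi)$ and radius $c_0\varrho(\xi)$. The image $D(\xi)$ of this inverse contains the disc with centre $\xi$ and radius $c_0\varrho(\xi)/K$.

Choose a Whitney family $D_i=D(\xi_i)$ with bounded overlap, and a partition of unity $\phi_i$ supported in the halves of these inner discs, with $|\nabla\phi_i|\lesssim1/\varrho$. Ne\v cas' inequality on a Euclidean disc \cite{GR} is scale invariant. It provides constants $q_i$ with $\|q-q_i\|_{L^2(D_i)}\lesssim N_{D_i}(q)$. By adding the extremal test functions, we see that $\sum_iN_{D_i}(q)^2\lesssim N_\Om(q)^2$.

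If the supports of $\phi_i$ and $\phi_j$ meet, then $D_i\cap D_j$ contains a disc of comparable size. This controls $q_i-q_j$, and so $\wt q:=\sum_iq_i\phi_i$ satisfies
\[
\|q-\wt q\|_{L^2}+\|\varrho\nabla\wt q\|_{L^2}\lesssim N_\Om(q).
\]
The inequality $\inf_c\|\wt q-c\|_{L^2}\lesssim\|\varrho\nabla\wt q\|_{L^2}$ holds on the fixed domain $\Om$, by Hardy's inequality in $\xi_2$ and Poincar\'e's inequality away from the boundary. This proves \eqref{es:necas}.

For $\varphi=(\xi_2+b)e_2\in\CV$ we have $\int_\Om\CA:\nabla\varphi=\int_\Om\pa_1X_1=|\Om|$. This test function controls the constant $c$, and the second assertion follows.

Finally, write $\nabla u(\nabla X)^{-1}=\frac12\BD_X(u)+\varpi\mathbb J$, where $\mathbb J$ is the rotation by $\pi/2$. In local Eulerian coordinates, $\nabla\varpi$ is a linear combination of first derivatives of $\BD_X(u)$, with constant coefficients. Hence $N_\Om(\varpi)\lesssim\|\BD_X(u)\|_{L^2}$. By \eqref{es:necas}, there is $c\in\R$ with
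\[
\|\nabla u-c\,\mathbb J\nabla X\|_{L^2}\lesssim\|\BD_X(u)\|_{L^2}.
\]
The mean of $\pa_1u$ is $0$ and the mean of $\pa_1X$ is $e_1$. Therefore $|c|\lesssim\|\BD_X(u)\|_{L^2}$, and Poincar\'e's inequality concludes the proof.
\end{proof}
\end{appendix}

\end{document}
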